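\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\G}{\Gamma}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Quasi-representations of solvable groups and Schatten norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive sharp lower bounds for the defect of quasi-representations of certain solvable groups. It follows that Abels' finitely presented solvable group is not Frobenius approximable, which answers a question of Thom. More precisely, the Abels group of size $d+2$ is approximable in the Schatten $p$-norm if and only if $p>d$. Every rational number $\geq 1$ is the threshold of some finitely generated solvable group, and there is a finitely presented solvable group which is not approximable for any finite $p$.
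\end{abstract}
\maketitle

\section{Introduction}

If a unitary matrix $w$ is a product of commutators, then $\det w=1$ and hence $\frac{1}{2\pi i}\Tr\log w$ is an integer. Kazhdan \cite{Kazhdan} used this winding number to find almost representations which are far from all representations. It also detects the almost commuting unitaries of Voiculescu \cite{Voi}, and Exel and Loring \cite{EL} identified it with a K-theoretic index. Dadarlat \cite{Dad} extended their formula to every countable group $\G$. In particular, he showed that the winding number of a sufficiently multiplicative quasi-representation $\G\to U(n)$ along a relation $\prod_i[a_i,b_i]=1$ depends only on the class of the relation in $H_2(\G,\Z)$. In these works integrality prevents a given quasi-representation from being corrected. We have a different purpose, namely to show that very accurate quasi-representations of certain groups do not exist.

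Let $\|y\|_p=(\Tr|y|^p)^{1/p}$ be the unnormalized Schatten norm and let $\|y\|_\infty$ be the operator norm. A sequence of maps $\pi_k:\G\to U(n_k)$ is a \emph{$p$-asymptotic homomorphism} if
\[
\lim_{k\to\infty}\|\pi_k(gh)-\pi_k(g)\pi_k(h)\|_p=0,\qquad g,h\in\G.
\]
A countable group $\G$ is \emph{$p$-approximable} if it admits such a sequence with $\liminf_k\|\pi_k(g)-1\|_p>0$ for all $g\neq1$. For $p=2$ one says that $\G$ is Frobenius approximable, and for $p=\infty$ that $\G$ is MF.

De Chiffre, Glebsky, Lubotzky and Thom \cite{DGLT} found the first groups which are not Frobenius approximable. Their result was extended to $1<p<\infty$ by Lubotzky and Oppenheim \cite{LO} and to $p=1$ by Bachner, Dogon and Lubotzky \cite{BDL}. Further examples are given in \cite{BLSW}. These groups are central extensions of higher rank lattices, and the proofs rest on cohomology vanishing theorems which strengthen property (T). Property (T) is also behind recent examples of groups which are not MF, see the appendix to \cite{FSS}. On the other hand, all amenable groups are MF by the theorem of Tikuisis, White and Winter \cite{TWW}. Thom asked in his ICM address \cite{Thom} whether all amenable groups, or at least all solvable groups, are Frobenius approximable. To our knowledge no amenable group was known to fail $p$-approximability for any $p$.

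For $d\geq1$, let $A_d$ be the group of upper triangular matrices of size $d+2$ over $\Z[1/2]$ whose diagonal entries are integral powers of $2$, the first and the last being $1$. We index rows and columns by $0,\dots,d+1$ and write $e_{ij}(r)$ for the elementary matrices. The matrices $z(r)=e_{0,d+1}(r)$ are central, and we set
\[
\G_d=A_d/z(\Z).
\]
The group $\G_2$ is the well-known example of Abels \cite{Abels}. The groups $A_d$, and hence the groups $\G_d$, are finitely presented for all $d\geq2$, \cite{Abels}, \cite{AB}.

\begin{theorem}\label{thm:abels}
Let $d\geq1$ and $1\leq p\leq\infty$. The group $\G_d$ is $p$-approximable if and only if $p>d$. In particular, $\G_2$ is a finitely presented solvable group of derived length three which is not Frobenius approximable.
\end{theorem}

The derived length cannot be lowered, see Remark~\ref{rem:metabelian}. The obstruction is the following inequality, whose exponent is optimal.

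\begin{theorem}\label{thm:ineq}
Let $d\geq1$, let $m\geq2$ be an even integer and set $\alpha=d/\log_2m$. There is $c=c(d,m)>0$ such that for all $n\geq 1$, all $1\leq p\leq\infty$ and all $t,a_1,\dots,a_d,b_1,\dots,b_d\in U(n)$, at least one of the matrices
\begin{equation}\label{eq:defects}
a_ia_j-a_ja_i,\qquad ta_jt^*-a_j^m,\qquad b_ia_jb_i^*-(-1)^{\delta_{ij}}a_j\qquad(1\leq i,j\leq d)
\end{equation}
has Schatten $p$-norm at least $c\,n^{1/p-1/\alpha}$.
\end{theorem}

Furthermore, we show in Theorem~\ref{thm:rational} that for each rational $\alpha\geq1$ there is a finitely generated solvable group which is $p$-approximable exactly when $p>\alpha$. Thus no two values of $p$ define the same class of groups. In Theorem~\ref{thm:allp} we exhibit a finitely presented solvable group which is not $p$-approximable for any $p<\infty$. Frobenius approximability also fails to pass to quotients by finite central subgroups and to semidirect products with $\Z$, see Corollary~\ref{cor:perm}.

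In the language of \cite{Dad}, Example~\ref{ex:divisible} relates $\G_1$ to a two-homology class which is divisible by all powers of $2$. For $d=1$ and $m=2$, the integrality of the winding number proves Theorem~\ref{thm:ineq} directly (Proposition~\ref{prop:one}). The trace of a logarithm is controlled only by the trace norm. In the general case we therefore omit the trace and work with the difference of two branches of the logarithm, normalized to have spectrum in $\{\pm1\}$.

The closest earlier work concerns the hyperlinear profile, that is, the dimension needed to reach a given accuracy in the normalized Hilbert--Schmidt norm. Slofstra and Vidick \cite{SV} obtained a polynomial lower bound from the fact that a unitary matrix cannot be conjugate both to its square and to its negative. Slofstra \cite{Slofstra} obtained a superpolynomial bound by producing many almost anticommuting involutions from finitely many relations. We use both ideas. Together with Lemma~\ref{lem:split}, a superpolynomial bound for a central involution already rules out $p$-approximability for finite $p$. What we add is that the groups are solvable and that the exponent is exact, including at the endpoint, as is needed for $\G_2$. That $\G_2$ is MF was first shown by Carri\'on, Dadarlat and Eckhardt \cite{CDE}.

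\section{Two-homology and lower bounds for the defect}

We write $[g,h]=ghg^{-1}h^{-1}$. Let $\log$ be the branch of the logarithm with imaginary part in $(-\pi,\pi]$. For $w\in U(n)$ put
\[
\kappa(w)=\frac1{2\pi i}\Tr\log w,\qquad\text{so that}\qquad e^{2\pi i\kappa(w)}=\det w.
\]
If $w$ is a product of commutators close to $1$, then $\kappa(w)$ is the winding number considered in \cite{Kazhdan}, \cite{EL}, \cite{Dad}.

Consider the following elements of $\G_d$, where $1\leq j\leq d$:
\begin{equation}\label{eq:elements}
a_j=e_{0j}(1),\quad b_j=e_{j,d+1}(\tfrac12),\quad t=\diag(1,\tfrac12,\dots,\tfrac12,1),\quad J=z(\tfrac12).
\end{equation}
The element $J$ is central of order two, and the relations
\begin{equation}\label{eq:relations}
[a_i,a_j]=1,\qquad ta_jt^{-1}=a_j^m,\qquad[b_i,a_j]=J^{\delta_{ij}}
\end{equation}
hold with $m=2$.

\begin{example}\label{ex:divisible}
In the quotient of $A_1$ by $z(\Z[1/2])$ the images of $a_1$ and $b_1$ commute, and so they define a two-homology class. This class is divisible by every $2^k$. Correspondingly, $J$ is the $2^k$-th power of the central commutator
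\[
z(2^{-k-1})=[e_{01}(1),e_{12}(2^{-k-1})].
\]
An irreducible representation $\G_1\to U(n)$ sends this commutator to a scalar of determinant one. If $J$ is sent to $-1$, the scalar has order $2^{k+1}$, and hence $2^{k+1}$ divides $n$ for all $k$. Thus $J$ acts trivially in all finite dimensional unitary representations.
\end{example}

A quasi-representation controls only finitely many relations, so we use the single relation $ta_1t^{-1}=a_1^2$ in place of infinite divisibility. We also let the branch cut move. For $u\in U(n)$ define $\kappa_u\in L^1(\R/\Z)$ by
\[
\kappa_u(\theta)=\kappa(e^{2\pi i\theta}u)=\sum_{j=1}^n\langle\theta+\lambda_j\rangle,
\]
where $e^{2\pi i\lambda_j}$ are the eigenvalues of $u$ and $\langle\theta\rangle$ is the representative of $\theta+\Z$ in $(-\frac12,\frac12]$. This function depends only on the conjugacy class of $u$. The next lemma is a form of Kre\u{\i}n's estimate for the spectral shift function.

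\begin{lemma}[cf.\ \cite{Krein}]\label{lem:krein}
If $u,v\in U(n)$, then $\|\kappa_u-\kappa_v\|_{L^1}\leq\frac12\|u-v\|_1$.
\end{lemma}

\begin{proof}
Write $v=ue^{iH}$ with $H=H^*$ and $\|H\|_\infty\leq\pi$. Then $\|H\|_1\leq\frac\pi2\|u-v\|_1$. By Rellich's theorem \cite[Ch.~II]{Kato}, applied to a Cayley transform, the path $s\mapsto ue^{isH}$ locally admits an analytic orthonormal basis of eigenvectors $\psi_j(s)$ with analytic eigenvalues $e^{2\pi i\lambda_j(s)}$. Differentiation gives $2\pi\lambda_j'=\psi_j^*H\psi_j$, and so $\sum_j|\lambda_j'|\leq\|H\|_1/2\pi$. Translation by $\lambda$ changes the function $\langle\cdot\rangle$ by at most $2|\lambda|$ in $L^1$. Hence $\|\kappa_u-\kappa_v\|_{L^1}\leq\|H\|_1/\pi$.
\end{proof}

\begin{proposition}\label{prop:one}
If $a,b,t\in U(n)$, then $\|tat^*-a^2\|_1+\|bab^*+a\|_1\geq\frac12$.
\end{proposition}

\begin{proof}
Taking determinants, we see that $\kappa_a(\theta)-n\theta-\kappa(a)$ is an integer. Therefore
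\[
\|\kappa_a\|_{L^1}\geq\int_0^1\mathrm{dist}(n\theta+\kappa(a),\Z)\,d\theta=\frac14.
\]
The identity $\langle2\theta\rangle=\langle\theta+\frac14\rangle+\langle\theta-\frac14\rangle$ holds almost everywhere and gives
\[
2\kappa_a(\theta+\tfrac14)=\kappa_{a^2}(2\theta)+(\kappa_a-\kappa_{-a})(\theta+\tfrac14).
\]
Translations and the doubling map preserve Lebesgue measure on $\R/\Z$, so that
\[
2\|\kappa_a\|_{L^1}\leq\|\kappa_a\|_{L^1}+\|\kappa_a-\kappa_{a^2}\|_{L^1}+\|\kappa_a-\kappa_{-a}\|_{L^1}.
\]
Since $\kappa_a=\kappa_{tat^*}=\kappa_{bab^*}$, the statement follows from Lemma~\ref{lem:krein}.
\end{proof}

We now replace the function $\kappa_a-\kappa_{-a}$ by an operator. For $\lambda\in\T$ let
\[
h(\lambda)=\frac1{\pi i}\big(\log\lambda-\log(-\lambda)\big).
\]
Then $h(\lambda)=1$ if $\arg\lambda\in(0,\pi]$ and $h(\lambda)=-1$ otherwise. For a unitary $u$, the matrix $h(u)$ is a self-adjoint unitary, $h(-u)=-h(u)$, and $\Tr h(e^{2\pi i\theta}u)=2(\kappa_u-\kappa_{-u})(\theta)$.

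In the rest of this section we use the normalized trace $\tr=\frac1n\Tr$ and the normalized norms $|y|_q=(\tr|y|^q)^{1/q}$ for $q=1,2$. Integrals over $\T$ refer to the Haar probability measure. The following averaging argument goes back to Connes.

\begin{lemma}[cf.\ \cite{Connes}]\label{lem:average}
Let $u,v\in U(n)$ and $\sigma\in\{\pm1\}$. Then
\begin{align}
\int_\T|vh(\zeta u)v^*-\sigma h(\zeta u)|_2\,d\zeta&\leq2\,|vuv^*-\sigma u|_1^{1/8},\label{eq:av1}\\
\int_{\T^2}|h(\zeta u)h(\zeta'v)-h(\zeta'v)h(\zeta u)|_2\,d\zeta\,d\zeta'&\leq2\,|uv-vu|_1^{1/8}.\label{eq:av2}
\end{align}
\end{lemma}

\begin{proof}
For $\lambda,\lambda'\in\T$, the set of $\zeta$ with $h(\zeta\lambda)\neq h(\zeta\lambda')$ has measure at most $|\lambda-\lambda'|/2$. Let $u=\sum\lambda E_\lambda$ and $u'=\sum\lambda'E'_{\lambda'}$ be the spectral decompositions of two unitaries. The numbers $\tr(E_\lambda E'_{\lambda'})$ form a probability distribution, and for every function $f$,
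\[
|f(u)-f(u')|_2^2=\sum_{\lambda,\lambda'}|f(\lambda)-f(\lambda')|^2\tr(E_\lambda E'_{\lambda'}).
\]
Using the Cauchy--Schwarz inequality we obtain
\[
\int_\T|h(\zeta u)-h(\zeta u')|_2^2\,d\zeta\leq2\sum_{\lambda,\lambda'}|\lambda-\lambda'|\tr(E_\lambda E'_{\lambda'})\leq2|u-u'|_2.
\]
Put $\phi(\delta)=(2\delta)^{1/2}$. Applied to the unitaries $vuv^*$ and $\sigma u$, this yields
\begin{equation}\label{eq:av0}
\int_\T|vh(\zeta u)v^*-\sigma h(\zeta u)|_2\,d\zeta\leq\phi(|vuv^*-\sigma u|_2).
\end{equation}
We use \eqref{eq:av0} with $\sigma=1$, first in the variable $\zeta'$ and then in the variable $\zeta$. As $\phi$ is concave and increasing, the left side of \eqref{eq:av2} is at most $\phi(\phi(|uv-vu|_2))$. Finally, $|y|_2\leq\phi(|y|_1)$ whenever $\|y\|_\infty\leq2$, and $\phi(\phi(\delta))\leq\phi(\phi(\phi(\delta)))\leq2\delta^{1/8}$ for $0\leq\delta\leq2$. Both inequalities follow.
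\end{proof}

In the next lemma the role of integrality is played by the fact that a nonzero projection has rank at least one. Estimates of this kind appear in \cite{CRSV} and \cite{Slofstra}. We need a version in which the individual errors are simply added, with no factor depending on $N$.

\begin{lemma}\label{lem:dimension}
Let $s_1,\dots,s_N,v_1,\dots,v_N\in U(n)$ with $s_\mu=s_\mu^*$ for all $\mu$, and set
\begin{equation}\label{eq:eta}
\eta=\sum_{\mu<\nu}|s_\mu s_\nu-s_\nu s_\mu|_2+\sum_{\mu\leq\nu}|v_\mu s_\nu v_\mu^*-(-1)^{\delta_{\mu\nu}}s_\nu|_2.
\end{equation}
If $\eta\leq1/6$, then $2^N\leq16n$.
\end{lemma}

\begin{proof}
Let $e_\mu^{\pm1}=(1\pm s_\mu)/2$ be the spectral projections of $s_\mu$ (the superscript is a label). For $x\in\{\pm1\}^N$ put
\[
P(x)=e_1^{x_1}e_2^{x_2}\cdots e_N^{x_N}.
\]
For a matrix-valued function $F$ on $\{\pm1\}^N$ write $\|F\|^2=\sum_x|F(x)|_2^2$. For scalar functions $\|\cdot\|$ is the $\ell^2$-norm. If $e$ is a projection, then $|ey|_2^2+|(1-e)y|_2^2=|y|_2^2$, and similarly for multiplication on the right. Summing over the variables from the outermost factors inwards, we find that $\|P\|=1$, and that for each fixed matrix $y$,
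\begin{equation}\label{eq:pyth}
F(x)=\pm\, e_1^{x_1}\cdots e_{\nu-1}^{x_{\nu-1}}\,y\,e_{\nu+1}^{x_{\nu+1}}\cdots e_N^{x_N}\quad\Longrightarrow\quad\|F\|=\sqrt2\,|y|_2.
\end{equation}
The sign may depend on $x$, and no relation between the $s_\mu$ is used here. If $P'$ is formed in the same way from self-adjoint unitaries $s_1',\dots,s_N'$, then a telescoping sum and \eqref{eq:pyth} give
\begin{equation}\label{eq:lip}
\|P-P'\|\leq\sum_\nu|s_\nu-s_\nu'|_2.
\end{equation}

We first show that $f(x)=|P(x)|_2$ is nearly constant. For $1\leq\mu\leq N+1$ let
\[
f_\mu(x)=2^{-(\mu-1)/2}\,|e_\mu^{x_\mu}\cdots e_N^{x_N}|_2,
\]
so that $f_1=f$ and $f_{N+1}=2^{-N/2}$. For $\mu\leq N$, let $f_\mu'$ be obtained from $f_\mu$ by changing the sign of $x_\mu$. Apply \eqref{eq:lip} to the tuples $(v_\mu s_\nu v_\mu^*)_{\nu\geq\mu}$ and $(-s_\mu,s_{\mu+1},\dots,s_N)$. Since conjugation by $v_\mu$ preserves $|\cdot|_2$, we get
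\[
\|f_\mu-f_\mu'\|\leq\sum_{\nu\geq\mu}|v_\mu s_\nu v_\mu^*-(-1)^{\delta_{\mu\nu}}s_\nu|_2.
\]
Now $f_{\mu+1}^2=\frac12(f_\mu^2+(f_\mu')^2)$, so $f_{\mu+1}$ lies pointwise between $f_\mu$ and $f_\mu'$. Thus $\|f_\mu-f_{\mu+1}\|\leq\|f_\mu-f_\mu'\|$, and summation over $\mu$ gives
\begin{equation}\label{eq:uniform}
\|f-2^{-N/2}\|\leq\eta.
\end{equation}

Next we show that $P$ is nearly idempotent. The identity
\[
1-P(x)=\sum_\mu e_1^{x_1}\cdots e_{\mu-1}^{x_{\mu-1}}e_\mu^{-x_\mu}
\]
implies that $|P(x)-P(x)^2|_2\leq\sum_\mu|e_\mu^{-x_\mu}P(x)|_2$. Move $e_\mu^{-x_\mu}$ to the right until it meets $e_\mu^{x_\mu}$, which annihilates it. This gives
\[
e_\mu^{-x_\mu}P(x)=\sum_{\nu<\mu}\pm\, e_1^{x_1}\cdots e_{\nu-1}^{x_{\nu-1}}\,\frac{s_\mu s_\nu-s_\nu s_\mu}{4}\,e_{\nu+1}^{x_{\nu+1}}\cdots e_N^{x_N}.
\]
By \eqref{eq:pyth} and the triangle inequality, $\|P-P^2\|\leq\eta$.

Let $B$ be the set of $x$ with $\|P(x)\|_\infty\leq1/2$. For $x\in B$ we have $f(x)\leq2|P(x)-P(x)^2|_2$, and hence $\|f1_B\|\leq2\eta$. For $x\notin B$ we have $f(x)^2\geq1/(4n)$. Since $\|f\|=1$, the complement of $B$ has at most $4n$ elements. Using \eqref{eq:uniform} we conclude that
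\[
1\leq\|f1_B\|+\|f1_{B^c}\|\leq3\eta+(4n\,2^{-N})^{1/2}.
\]
If $\eta\leq1/6$, this forces $2^N\leq16n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Let $\ep$ be the maximum of $|y|_1$ over the matrices $y$ in \eqref{eq:defects}. Since $\|y\|_p\geq n^{1/p}|y|_1$, it suffices to prove that $\ep\geq c\,n^{-1/\alpha}$.

For unitaries $u,v$ and $M\geq1$ one has $|u^M-v^M|_1\leq M|u-v|_1$. By induction on $r\geq0$,
\[
|t^ra_jt^{-r}-a_j^{m^r}|_1\leq(1+m+\dots+m^{r-1})\ep\leq m^r\ep.
\]
Setting $w=t^ra_jt^{-r}$ and comparing $w$ with $a_j^{m^r}$, we deduce that
\begin{equation}\label{eq:levels}
|a_iw-wa_i|_1\leq3m^r\ep,\qquad|b_iwb_i^*-\sigma w|_1\leq3m^r\ep,
\end{equation}
where $\sigma=(-1)^{\delta_{ij}m^r}$. Because $m$ is even, $\sigma=-1$ exactly when $r=0$ and $i=j$.

Let $k$ be the least integer with $2^{dk}>16n$ and let $N=dk$. Order the $N$ pairs $\mu=(l,j)$, $0\leq l<k$, $1\leq j\leq d$, lexicographically. Choose $\zeta_\mu\in\T$ independently and uniformly at random, and set
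\[
u_\mu=t^la_jt^{-l},\qquad v_\mu=t^lb_jt^{-l},\qquad s_\mu=h(\zeta_\mu u_\mu).
\]
Suppose that $\mu\leq\nu$ and that their first coordinates differ by $r$. Conjugating \eqref{eq:levels} by a power of $t$, we obtain
\[
|u_\mu u_\nu-u_\nu u_\mu|_1\leq3m^r\ep,\qquad|v_\mu u_\nu v_\mu^*-(-1)^{\delta_{\mu\nu}}u_\nu|_1\leq3m^r\ep.
\]
There are at most $d^2(k-r)$ such pairs $(\mu,\nu)$. By Lemma~\ref{lem:average}, the expected value of the quantity $\eta$ from \eqref{eq:eta} is at most
\[
4d^2\sum_{r=0}^{k-1}(k-r)(3m^r\ep)^{1/8}\leq C\,(m^k\ep)^{1/8},\qquad C=4\cdot3^{1/8}d^2\sum_{l\geq1}l\,2^{-l/8}.
\]
On the other hand $2^N>16n$, so Lemma~\ref{lem:dimension} shows that $\eta>1/6$ for every choice of the $\zeta_\mu$. Hence $\ep\geq(6C)^{-8}m^{-k}$. By the minimality of $k$, $m^{k-1}=2^{d(k-1)/\alpha}\leq(16n)^{1/\alpha}$. The theorem follows with $c=(6C)^{-8}m^{-1}16^{-1/\alpha}$.
\end{proof}

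\section{Solvable groups with nontrivial thresholds}

Throughout this section, once $p$ is fixed, we write $y\sim y'$ for two sequences of matrices with $\|y_k-y_k'\|_p\to0$, and we often omit the index $k$. A $p$-asymptotic homomorphism satisfies $\pi(1)\sim1$ and $\pi(g^{-1})\sim\pi(g)^*$. Hence it respects each fixed relation of the group up to $\sim$. We begin with a standard perturbation argument.

\begin{lemma}\label{lem:split}
Let $Z$ be a finite central subgroup of exponent two of a group $H$, and let $\pi$ be a $p$-asymptotic homomorphism of $H$. There are $p$-asymptotic homomorphisms $\pi^\chi$, indexed by the characters of $Z$ and acting on mutually orthogonal, possibly zero, subspaces, such that $\pi(g)\sim\bigoplus_\chi\pi^\chi(g)$ for $g\in H$ and $\pi^\chi(g)\sim\chi(g)1$ for $g\in Z$.
\end{lemma}

\begin{proof}
Treating the elements of a basis of $Z$ one at a time, we may assume that $Z=\{1,J\}$. Let $S$ be obtained from $\pi(J)$ by moving each eigenvalue $\lambda$ to a nearest point of $\{\pm1\}$. It moves by at most $|\lambda^2-1|$. Since $\pi(J)^2\sim1$, we have $S\sim\pi(J)$.

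For $g\in H$, the contraction $Y=\frac12(\pi(g)+S\pi(g)S)$ commutes with $S$, and $Y\sim\pi(g)$ because $J$ is central. Write $Y=\rho(g)|Y|$ with $\rho(g)$ a unitary commuting with $S$. Then
\[
\|\rho(g)-Y\|_p=\|1-|Y|\|_p\leq\|1-Y^*Y\|_p\to0.
\]
The restrictions of $\rho$ to the two eigenspaces of $S$ have the required properties.
\end{proof}

\begin{proposition}\label{prop:criterion}
Let $d,m,\alpha$ be as in Theorem~\ref{thm:ineq} and let $1\leq p\leq\alpha$. Let $Z$ be a finite central subgroup of exponent two of a group $H$, and let $J\in Z$. Suppose that for each character $\chi$ of $Z$ with $\chi(J)=-1$ there are $t,a_1,\dots,a_d,b_1,\dots,b_d\in H$ such that
\[
[a_i,a_j]=1,\qquad ta_jt^{-1}=a_j^m,\qquad[b_i,a_j]\in Z,\qquad\chi([b_i,a_j])=(-1)^{\delta_{ij}}.
\]
Then $\pi(J)\sim1$ for every $p$-asymptotic homomorphism $\pi$ of $H$. In particular, this holds if $J$ is a central involution of $H$ and the relations \eqref{eq:relations} have a solution in $H$.
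\end{proposition}

\begin{proof}
Decompose $\pi$ as in Lemma~\ref{lem:split} and let $\chi(J)=-1$. For the unitaries $\pi_k^\chi(t)$, $\pi_k^\chi(a_j)$, $\pi_k^\chi(b_j)$, all the matrices \eqref{eq:defects} tend to zero in the $p$-norm. If $\pi^\chi_k$ has dimension $n\geq1$, then by Theorem~\ref{thm:ineq} one of them has $p$-norm at least $c\,n^{1/p-1/\alpha}\geq c$. Therefore $\pi_k^\chi$ acts on the zero space for all large $k$. Only the characters with $\chi(J)=1$ remain, and so $\pi(J)\sim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abels}]
If $p\leq d$, we apply Proposition~\ref{prop:criterion} with $m=2$ to the elements \eqref{eq:elements}. Since $J\neq1$, the group $\G_d$ is not $p$-approximable.

Now let $p>d$. For an odd integer $q\geq3$ put $\omega=e^{2\pi i/q}$. Elements of $\Z[1/2]$ can be reduced modulo $q$, and we interpret $\omega^r$ for $r\in\Z[1/2]$ in this way. Define a monomial representation $\sigma_q$ of $A_d$ on $\ell^2((\Z/q)^d)$ by
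\[
\sigma_q\begin{pmatrix}1&\xi&r\\0&B&y\\0&0&1\end{pmatrix}\delta_x=\omega^{\xi x+r}\,\delta_{Bx+y}.
\]
Here $B$ is the middle $d\times d$ block, $\xi$ is a row and $y$ is a column. This is a representation because the displayed matrix sends the column $(w,x,1)$ to $(w+\xi x+r,Bx+y,1)$. Note that $\sigma_q(z(r))=\omega^r1$.

Choose a section $g\mapsto\tilde g$ of $A_d\to\G_d$ and set $\pi_q(g)=\sigma_q(\tilde g)$. Given $g,h\in\G_d$, there is an integer $\beta$ with $\tilde g\tilde h=z(\beta)\widetilde{gh}$. Hence
\[
\|\pi_q(gh)-\pi_q(g)\pi_q(h)\|_p=|\omega^\beta-1|\,q^{d/p}\leq2\pi|\beta|\,q^{d/p-1},
\]
which tends to zero as $q\to\infty$.

It remains to show that $\liminf_q\|\pi_q(g)-1\|_\infty>0$ for $g\neq1$. Let $\xi,r,B,y$ be the blocks of $\tilde g$. If $(B,y)\neq(1,0)$, then for large $q$ the map $x\mapsto Bx+y$ moves a point of $(\Z/q)^d$, and so $\|\pi_q(g)-1\|_\infty\geq\sqrt2$. If $(B,y)=(1,0)$ and $\xi\neq0$, then $\pi_q(g)$ has trace zero for large $q$, and so $\|\pi_q(g)-1\|_\infty\geq1$. In the remaining case $r=e/2^{l+1}$ with $e$ odd and $l\geq0$, and $\pi_q(g)=\omega^r1$. Then
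\[
(\omega^r)^{2^l}=\omega^{e(q+1)/2}=(-\exp(\pi i/q))^e\longrightarrow-1,
\]
so that $\liminf_q|\omega^r-1|\geq2^{1-l}$.
\end{proof}

\begin{remark}
The elements $a_1$ and $b_1^2$ commute in $\G_d$ and define a class in $H_2(\G_d,\Z)$. The invariant of \cite{Dad} along this class is
\[
\kappa([\pi_q(a_1),\pi_q(b_1^2)])=\kappa(\omega1_{q^d})=q^{d-1}\neq0.
\]
For $d=1$, the matrices $\pi_q(a_1)$ and $\pi_q(b_1^2)$ are, up to scalars, the unitaries of Kazhdan and Voiculescu.
\end{remark}

\begin{remark}\label{rem:metabelian}
A countable group whose finitely generated subgroups are residually finite is $p$-approximable for all $p$. Indeed, one can use the regular representations of finite quotients of larger and larger finitely generated subgroups. Finitely generated metabelian groups are residually finite by a theorem of Hall \cite{Hall}. Hence all countable metabelian groups are $p$-approximable for all $p$.
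\end{remark}

We turn to thresholds which are not integers.

\begin{theorem}\label{thm:rational}
Let $d\geq1$, let $m\geq2$ be even and set $\alpha=d/\log_2m$. There is a finitely generated solvable group of derived length at most three which, for $1\leq p\leq\infty$, is $p$-approximable if and only if $p>\alpha$. In particular, every rational number $\alpha\geq1$ occurs, and for all $1\leq p<p'\leq\infty$ there is such a group which is $p'$-approximable but not $p$-approximable.
\end{theorem}

\begin{proof}
Let $\Omega$ be the compact space of arrays $x=(x_{j,l})$, $1\leq j\leq d$, $l\in\Z$, with entries in $\{0,1\}$. We refer to $l$ as the position. Let $b_j$ be the homeomorphism of $\Omega$ which flips the entry $x_{j,0}$, and let $t$ be the shift $(tx)_{j,l}=x_{j,l-1}$. They generate the metabelian group $L=(\Z/2)^d\wr\Z$.

Let $M$ be the set of functions $f:\Omega\to\T$ for which there is $C>0$ such that, for all $k\geq0$,
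\[
|f(x)-f(y)|\leq Cm^{-k}\quad\text{whenever $x$ and $y$ agree at all positions $-C\leq l<k$}.
\]
This is an $L$-invariant abelian group of continuous functions. Form $M\rtimes L$, where $gfg^{-1}=f\circ g^{-1}$. The functions
\[
a_j(x)=\exp\Big(\pi i\sum_{l\geq0}x_{j,l}\,m^{-l}\Big)
\]
belong to $M$. Let $G$ be the subgroup of $M\rtimes L$ generated by $t$, the $a_j$ and the $b_j$. Its derived length is at most three. Since $m$ is even, the relations \eqref{eq:relations} hold, with $J$ the constant function $-1$. By Proposition~\ref{prop:criterion}, $G$ is not $p$-approximable for $p\leq\alpha$.

Let $\Omega_k\subset\Omega$ be the set of $k$-periodic arrays, so that $|\Omega_k|=2^{dk}$. The group $L$ acts on $\Omega_k$ through $(\Z/2)^d\wr\Z/k$: the element $t$ acts by the shift, and $b_j$ flips all the entries $x_{j,l}$ with $l\in k\Z$. Denote this action by $g*x$ and the associated permutation representation by $U_k$. For each $g\in L$ there is $C_g$ such that, for all large $k$ and all $x\in\Omega_k$,
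\begin{equation}\label{eq:window}
g*x\ \text{ and }\ gx\ \text{ agree at all positions }|l|<k-C_g.
\end{equation}
For $f\in M$, let $D_k(f)$ be the operator of multiplication by $f$ on $\ell^2(\Omega_k)$. Put $\pi_k(fg)=D_k(f)U_k(g)$. Both $D_k$ and $U_k$ are homomorphisms. By \eqref{eq:window} and the definition of $M$,
\[
\|U_k(g)D_k(f)U_k(g)^*-D_k(f\circ g^{-1})\|_\infty=\max_{x\in\Omega_k}|f(g^{-1}*x)-f(g^{-1}x)|=O(m^{-k}).
\]
Thus the multiplicative defect of $\pi_k$ on any fixed pair of elements has $p$-norm
\begin{equation}\label{eq:sharp}
O(2^{dk/p}m^{-k})=O\big(|\Omega_k|^{1/p-1/\alpha}\big),
\end{equation}
which tends to zero if $p>\alpha$.

Every nonempty open subset of $\Omega$ meets $\Omega_k$ for all large $k$. If $g\neq1$, then for some $(j,l)$ the open set $\{x:(gx)_{j,l}\neq x_{j,l}\}$ is nonempty. By \eqref{eq:window}, for large $k$ there is $x\in\Omega_k$ with $g*x\neq x$, and so $\|\pi_k(fg)-1\|_\infty\geq\sqrt2$. If $g=1$ and $f\neq1$, then $\|\pi_k(f)-1\|_\infty\to\max_\Omega|f-1|>0$. Hence $G$ is $p$-approximable for $p>\alpha$.

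The last assertions follow by taking $m$ to be a power of $2$ and by choosing a rational $\alpha\in[p,p')$.
\end{proof}

Since $\pi_k(J)=-1$ in this construction, \eqref{eq:sharp} also shows that the exponent in Theorem~\ref{thm:ineq} is optimal for all $d$, $m$ and $p$.

To treat all finite $p$ with one finitely presented group, we enlarge the coefficient ring. Let
\[
R_0=\Z[X,X^{-1},(1+X)^{-1}],\qquad R=R_0[1/2].
\]
Let $Q_0\cong\Z^2$ be the multiplicative group generated by $X$ and $1+X$, and let $Q\cong\Z^3$ be generated by $Q_0$ and $2$. Then $Q_0$ generates $R_0$ and $Q$ generates $R$ as additive groups. Let $A$ be the group of upper triangular $5\times5$ matrices over $R$, indexed by $0,\dots,4$, with diagonal in
\[
T=Q_0\times Q\times Q\times Q\times\{1\}.
\]
The subgroup $e_{04}(R_0)$ is the normal closure of $e_{04}(1)$ in $A$. We set $\G_\infty=A/e_{04}(R_0)$. The next lemma combines the constructions of Abels \cite{Abels} and Baumslag \cite{Baumslag}.

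\begin{lemma}\label{lem:fp}
The groups $A$ and $\G_\infty$ are finitely presented.
\end{lemma}

\begin{proof}
It suffices to consider $A$. The group $R_0\rtimes Q_0$ is finitely presented by \cite{Baumslag}. So is $R\rtimes Q$, which is its ascending HNN extension along $(r,u)\mapsto(2r,u)$.

Let $\Phi$ be the set of pairs $(i,j)\neq(0,4)$ with $0\leq i<j\leq4$. The group $T$ acts on $e_{ij}(R)$ through the homomorphism $\gamma_{ij}:T\to Q$, $\gamma_{ij}(t)=t_i/t_j$, which is split surjective for $(i,j)\in\Phi$. Hence $e_{ij}(R)\rtimes T\cong(R\rtimes Q)\times\ker\gamma_{ij}$ is finitely presented. Let $\tilde A$ be the free product of these groups for $(i,j)\in\Phi$, amalgamated over $T$, modulo the instances with $r=s=1$ of the relations
\begin{align}
[e_{ij}(r),e_{kl}(s)]&=1&&\text{if }j\neq k,\ i\neq l,\ (i,j)\neq(k,l),\label{eq:st1}\\
[e_{ij}(r),e_{jk}(s)]&=e_{ik}(rs)&&\text{if }(i,k)\neq(0,4),\label{eq:st2}
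\end{align}
where all pairs of indices lie in $\Phi$. The group $\tilde A$ is finitely presented. We show that the natural map $\tilde A\to A$ is an isomorphism.

On the middle factor $Q^3$ of $T$, the maps $\gamma_{0j}$, $\gamma_{j4}$ and $\gamma_{ij}$ are given by the vectors $-\epsilon_j$, $\epsilon_j$ and $\epsilon_i-\epsilon_j$, where $\epsilon_1,\epsilon_2,\epsilon_3$ is the standard basis of $\Z^3$. Any two of these vectors which are neither equal nor opposite span a direct summand of rank two. Consequently the two maps $\gamma$ that correspond to the left side of \eqref{eq:st1} or \eqref{eq:st2} define a surjection $T\to Q^2$. Conjugating by $T$, we see that these relations hold in $\tilde A$ for all $r,s\in Q$. Since $Q$ generates $R$ additively, \eqref{eq:st1} holds for all $r,s\in R$. In the situation of \eqref{eq:st2}, $e_{ik}(R)$ then commutes with $e_{ij}(R)$ and $e_{jk}(R)$. The last two groups therefore generate a nilpotent group of class at most two. The commutator is thus biadditive, and \eqref{eq:st2} also holds for all $r,s\in R$.

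For $j=1,2,3$ define $z_j(r,s)=[e_{0j}(r),e_{j4}(s)]\in\tilde A$. Let $1\leq j<k\leq3$ and put
\[
x=e_{0j}(r),\quad y=e_{jk}(s),\quad w=e_{k4}(s'),
\]
\[
u=[x,y]=e_{0k}(rs),\quad v=[y,w]=e_{j4}(ss').
\]
By \eqref{eq:st1}, $x$ commutes with $w$, and $v$ commutes with $u$ and $w$. Hence
\[
xvx^{-1}=[uy,w]=u[y,w]u^{-1}[u,w]=v[u,w]=[u,w]v.
\]
This says that $z_j(r,ss')=z_k(rs,s')$. Taking $s=1$ and then $s'=1$, we find that $z_j(r,s)$ is independent of $j$ and depends only on the product $rs$. Denote it by $e_{04}(rs)$.

Given $(i,k)\in\Phi$, choose $j\in\{1,2,3\}\setminus\{i,k\}$. By \eqref{eq:st1}, $e_{ik}(R)$ commutes with $e_{0j}(R)$ and $e_{j4}(R)$, and hence with all the elements $e_{04}(r)$. It follows that $r\mapsto e_{04}(r)=[e_{01}(r),e_{14}(1)]$ is a homomorphism. Moreover $te_{04}(r)t^{-1}=e_{04}(t_0r)$ for $t\in T$. Thus all the additivity and commutator relations between upper triangular elementary matrices hold in $\tilde A$, together with the action of $T$. These relations allow one to write every element of $\tilde A$ as $t\prod_{i<j}e_{ij}(r_{ij})$, with the factors arranged by increasing $j-i$. Such a product is trivial in $A$ only if $t=1$ and all $r_{ij}=0$. Hence the surjection $\tilde A\to A$ is injective.
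\end{proof}

\begin{theorem}\label{thm:allp}
The finitely presented solvable group $\G_\infty$ is not $p$-approximable for any $1\leq p<\infty$.
\end{theorem}

\begin{proof}
Let $H$ be the subgroup of $\G_\infty$ generated by the images of the unipotent matrices and of $t=\diag(1,\frac12,1,1,1)$. For $f\in\F_2[X]$ choose a lift $\tilde f\in\Z[X]$ and let $J(f)$ be the image of $e_{04}(\tilde f/2)$ in $\G_\infty$. Since $\F_2[X]$ embeds in $R_0/2R_0$, the map $f\mapsto J(f)$ is an injective homomorphism from the additive group $\F_2[X]$ to the center of $H$.

Fix an integer $d\geq p$. Let $V\subset\F_2[X]$ be the space of polynomials of degree less than $d$, and let $F$ be the product of all nonzero elements of $V$. Let $V'$ be the space of polynomials of degree at most $\deg F$, and set
\[
Z=\{J(f):\deg f<d+\deg F\}.
\]
Let $\chi$ be a character of $Z$ with $\chi(J(F))=-1$. The bilinear pairing $(f,g)\mapsto\chi(J(fg))$ on $V\times V'$ has trivial kernel in $V$, since each nonzero $f\in V$ pairs nontrivially with $F/f$. Therefore there are $f_1,\dots,f_d\in V$ and $g_1,\dots,g_d\in V'$ such that $\chi(J(f_jg_i))=(-1)^{\delta_{ij}}$. The elements $a_j=e_{01}(\tilde f_j)$ and $b_i=e_{14}(\tilde g_i/2)$ of $H$ satisfy
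\[
[a_i,a_j]=1,\qquad ta_jt^{-1}=a_j^2,\qquad[b_i,a_j]=J(f_jg_i).
\]
By Proposition~\ref{prop:criterion} with $m=2$, every $p$-asymptotic homomorphism $\pi$ of $\G_\infty$ satisfies $\pi(J(F))\sim1$, although $J(F)\neq1$.
\end{proof}

\begin{corollary}\label{cor:perm}
The class of Frobenius approximable solvable groups is closed neither under quotients by central subgroups of order two nor under semidirect products with $\Z$.
\end{corollary}

\begin{proof}
The group $\G_1$ is Frobenius approximable by Theorem~\ref{thm:abels}. Taking block sums, we see that $\G_1\times\G_1$ is Frobenius approximable as well. In its quotient by the subgroup generated by $(J,J)$, the image of $(J,1)$ is a central involution. The relations \eqref{eq:relations} with $d=m=2$ are satisfied by this involution, the image of $(t,t)$ and the two copies of the pair $a_1,b_1$. By Proposition~\ref{prop:criterion} the quotient is not Frobenius approximable.

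The image $N$ of the unipotent matrices in $\G_2$ is metabelian, and hence Frobenius approximable by Remark~\ref{rem:metabelian}. The subgroup $N\rtimes\langle t\rangle\cong N\rtimes\Z$ of $\G_2$ contains the elements \eqref{eq:elements}, so it is not Frobenius approximable, again by Proposition~\ref{prop:criterion}.
\end{proof}

\end{document}
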